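\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate,geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Zp}{\mathbb{Z}_{(p)}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\M}{\overline{M}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\begin{abstract}
We prove that every complex Fano manifold of dimension $n$ and index greater than $(3n+2)/4$ has a $J$-function given by the hypergeometric formula for weighted complete intersections, up to a rescaling of the variable. The inequality cannot be made non-strict, and no assumption is made on the fundamental linear system. The main tool is a congruence between Gromov--Witten invariants of degree $p$ and of degree one, obtained from the integrality of Euler characteristics.
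\end{abstract}
\title{Quantum periods of Fano manifolds of large index}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents
\section*{Introduction}
Let $X$ be a complex Fano manifold of dimension $n$ and index $r$, so that $-K_X=rH$ with $H$ ample. Its coindex is $c=n+1-r$. The manifolds of coindex at most three were classified by Kobayashi--Ochiai \cite{KO}, Fujita \cite{Fuj} and Mukai \cite{Muk}. In large dimension, their lists contain only complete intersections in weighted projective spaces. It is natural to expect the same whenever the index is large compared with the dimension. For very ample $H$, this is a form of Hartshorne's conjecture proposed by Ionescu and Russo \cite{IR}. The classical method rests on cutting $X$ by members of $|H|$, and it gives no classification for $c\geq 4$.\\

Mirror symmetry suggests classifying Fano manifolds through their quantum differential equations instead (see \cite{Gol}). By Givental's theorem \cite{Giv} and its weighted version \cite{Prz}, the $J$-function of a smooth complete intersection of degrees $e_1,\dots,e_s$ in $\PP(w_0,\dots,w_{n+s})$, of index at least two, has coefficients
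\begin{equation}\label{eq:I}
I_d=\frac{\prod_{j=1}^{s}\prod_{k=1}^{e_jd}(e_jh+k)}{\prod_{i=0}^{n+s}\prod_{k=1}^{w_id}(w_ih+k)},\qquad h=c_1(H).
\end{equation}
The expectation above therefore predicts that the $J$-function of any Fano manifold of large index has this shape.

We prove this prediction, up to a rescaling, in every coindex (Theorem~\ref{th:main}):
\begin{quote}
\emph{If $4r>3n+2$, then there are positive integers $w_i,e_j$ with $\sum w_i-\sum e_j=r$, and a positive rational number $\lambda$, such that the coefficients of the $J$-function of $X$ are $J_d=\lambda^dI_d$ for all $d$.}
\end{quote}
The statement fails for the Grassmannian $G(2,5)$, where $4r=3n+2$. The theorem concerns Gromov--Witten invariants only. We do not prove that $X$ itself is a weighted complete intersection, nor that $\lambda=1$.\\

The proof has two parts. First, chains of lines give an analogue of Barth's theorem \cite{Bar} which needs no projective embedding. It implies that the quantum differential operator is $D^{n+1}-qP(D)$, for some polynomial $P$ with rational coefficients. It then remains to show that the roots of $P$ are rational, lie in $(-1,0)$, and have a Galois-invariant multiset of exponentials.

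This second part is arithmetic. For a prime $p$, we apply the Riemann--Roch theorem on the stack of stable maps of degree $p$. An Euler characteristic is an integer, so the $p$-adic denominators of the Gromov--Witten invariants must be cancelled by the maps having an automorphism of order $p$. These maps come from lines, and the gamma filtration isolates the leading term of their contribution. The result is a congruence valid for all Fano manifolds of index at least three (Theorem~\ref{th:cong}). Letting $p$ vary determines the shape of $P$.\\

The description of the inertia stack in terms of cyclic covers is due to Givental and Tonita \cite{GT}. Our congruence is modelled on those of Dwork for hypergeometric series \cite{Dwo}, and is in the spirit of the Frobenius structure on quantum connections conjectured by Bai, Pomerleano and Seidel \cite{BPS}. The closest earlier results on exponents are the theorems of Pomerleano--Seidel \cite{PS} and Chen \cite{Che}, which show that the regularized formal monodromy of the quantum connection is quasi-unipotent. They are not used here. Formula \eqref{eq:I} requires in addition the location of the exponents and their Galois invariance.

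In the last section we compute the spectrum of quantum multiplication by $h$, and deduce Conjecture $\Oc$ of \cite{GGI} when $4r>3n+2$.

\section{Notations}
Varieties are complex, and cohomology has rational coefficients. Throughout, $X$ is a smooth connected projective variety of dimension $n\geq1$, with an ample line bundle $H$ such that $-K_X=rH$ for an integer $r\geq 1$. We set $h=c_1(H)$ and $c=n+1-r$. Degrees of curves are taken with respect to $H$. The letter $p$ denotes a prime number, and $(x)_d=x(x+1)\cdots(x+d-1)$.\\

\paragraph{\bf Stable maps}
Let $\M_k(d)$ be the stack of $k$-pointed stable maps to $X$ of genus zero and degree $d$. Its virtual dimension is $n+rd+k-3$. We write $\ev_1,\dots,\ev_k$ for the evaluation maps, $L$ for the cotangent line at the first point, and $\psi=c_1(L)$. Unless otherwise stated, $H$ and $h$ are pulled back by $\ev_1$.

A \emph{line} is an unpointed stable map of degree one. It has source $\PP^1$ and no nontrivial automorphism. Thus $\M_0(1)$ is a projective scheme, the morphism $\M_1(1)\to\M_0(1)$ is a $\PP^1$-bundle, and
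\[
B:=\M_2(1)=\M_1(1)\times_{\M_0(1)}\M_1(1).
\]

\paragraph{\bf Quantum product and $J$-function}
Write $\langle\alpha,\beta\rangle_d=\int_{[\M_2(d)]^{\vir}}\ev_1^*\alpha\cdot\ev_2^*\beta$. Quantum multiplication by $h$ is defined by
\[
\int_X(h*\alpha)\beta=\int_Xh\alpha\beta+\sum_{d\geq1}dq^d\langle\alpha,\beta\rangle_d .
\]
The \emph{$J$-function} is $J=q^h\sum_{d\geq0}q^dJ_d$, where $J_0=1$ and, for $d\geq1$,
\[
J_d=\ev_{1*}\Big(\frac{1}{1-\psi}\cap[\M_1(d)]^{\vir}\Big)\in\HH^*(X).
\]
The component of $J_d$ in $\HH^{2i}(X)$ comes from $\psi^{rd-2+i}$. The \emph{quantum period} is the component in $\HH^0(X)$ of $\sum_dt^{rd}J_d$.

Let $D=q\,d/dq$. We use the following standard property \cite{Giv}, \cite[Chapter~10]{CK}. There is a $\Q[q]$-linear map $S\colon\HH^*(X)[q]\to\HH^*(X)[[q]][\log q]$ such that
\begin{equation}\label{eq:S}
S(1)=J,\qquad DS(\alpha)=S(h*\alpha)\quad\text{for }\alpha\in\HH^*(X).
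\end{equation}

\paragraph{\bf Riemann--Roch}
Let $M=\M_k(d)$, and let $I$ be an open and closed substack of its inertia stack. On $I$, a class $E\in K^0(M)$ decomposes into eigenparts $E_\zeta$ for the tautological automorphism, and we set $\Tr E=\sum\zeta E_\zeta$. The virtual tangent class decomposes into a fixed part $T_I$ and a moving part $N_I$. The fixed part of the obstruction theory defines $[I]^{\vir}$, whose dimension is the rank of $T_I$. The virtual Kawasaki--Riemann--Roch formula \cite{Ton} is
\begin{equation}\label{eq:KRR}
\chi(M,E\otimes\Oc^{\vir})=\sum_I\int_{[I]^{\vir}}\frac{\ch\Tr E}{\ch\Tr\lambda_{-1}(N_I^\vee)}\,\td(T_I),
\end{equation}
where $I$ runs over the connected components of the inertia stack. The left-hand side is an integer.\\

\paragraph{\bf Gamma filtration}
Let $F^k\subset K^0(B)$ be the gamma filtration (see \cite{FL}). It is multiplicative, and $F^k=0$ for large $k$. If $E\in K^0(B)$ has rank $e$, then $\gamma^k(E-e)\in F^k$, and
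\begin{equation}\label{eq:gamma}
\lambda_{-t}(E)=(1-t)^e\sum_{k\geq0}\gamma^k(E-e)\Big(\frac{-t}{1-t}\Big)^k .
\end{equation}
The Chern character of an element of $F^k$ vanishes in codimension less than $k$. Its component of codimension $k$ is a polynomial with integer coefficients in Chern classes of vector bundles.

\section{Cohomology in small degrees}
\begin{definition}
Let $Y$ be a variety. A class $\alpha\in\HH^j(Y)$ is \emph{negligible} if its pull-back along every morphism from a smooth variety to $Y$ is zero.
\end{definition}

The use of intersection cohomology in the next lemma is in the manner of \cite{BBFGK}.

\begin{lemma}\label{lem:negl}
Let $\alpha\in\HH^j(Y)$. Then $\alpha$ is negligible in each of the following cases.
\begin{enumerate}[(i)]
\item Its pull-back along some proper surjective morphism $Y'\to Y$ is negligible.
\item The variety $Y$ is irreducible, and $\alpha$ is negligible on the complement of a proper closed subset $Z$ of codimension at least $j$.
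\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $T\to Y$ be a morphism, with $T$ smooth and connected. Choose a closed subvariety of $T\times_YY'$ which is surjective and generically finite over $T$, and let $T'$ be a resolution of it. The class $\alpha$ vanishes on $T'$, and $\HH^*(T)\to\HH^*(T')$ is injective by the projection formula.

(ii) Let $\pi\colon\widetilde Y\to Y$ be a resolution, and normalize the intersection complex $\IC_Y$ to be $\Q$ on the smooth locus. By the decomposition theorem \cite{BBD}, $\IC_Y$ is a direct summand of $R\pi_*\Q$. Since $\HH^0(\widetilde Y)=\Q$, the composite $\Q\to\IC_Y\to R\pi_*\Q$ is a nonzero multiple of the canonical map. In view of (i), a class is therefore negligible if and only if its image in $\IH^j(Y)$ is zero. The same holds on $Y-Z$.

Let $\iota\colon Z\to Y$ be the inclusion. The complex $\iota^!\IC_Y[\dim Y]$ lies in perverse degrees at least $1$, so $\IH^j_Z(Y)=0$ for $j\leq\dim Y-\dim Z$. Hence $\IH^j(Y)\to\IH^j(Y-Z)$ is injective.
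\end{proof}

\begin{lemma}\label{lem:chain}
Assume that $2r>n+2$. There are irreducible closed subsets $\Sigma_0,\dots,\Sigma_m$ of $X$, with $\Sigma_0$ a point and $\Sigma_m=X$, and irreducible closed subsets $\Gamma_k\subset\Sigma_k\times\Sigma_{k+1}$ surjecting onto both factors, such that:
\begin{enumerate}[(i)]
\item $\Gamma_k$ is contained in the image of $(\ev_1,\ev_2)\colon B\to X\times X$;
\item $\dim\Gamma_k\geq\dim\Sigma_k+r-1$, and so $\dim\Sigma_{k+1}\geq r-1$.
\end{enumerate}
Moreover $\langle h^n,h^{r-1}\rangle_1>0$.
\end{lemma}
\begin{proof}
The Picard number of $X$ is one \cite{Wis}. Therefore two general points are joined by a chain of free rational curves of anticanonical degree at most $n+1$ \cite[IV.4.14]{Kol}. These curves are lines, since $2r>n+1$.

On the open subset $B^\circ\subset B$ of free lines, both evaluation maps are smooth of relative dimension $r-1$. By bend-and-break, the fibres of $B\to X\times X$ outside the diagonal are finite. Thus $\ev_2$ is generically finite on each component of each fibre of $\ev_1|_{B^\circ}$. All lines through a general point are free, so the last assertion follows from the ampleness of $H$.

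Let $W$ be the $m$-fold fibre product $B^\circ\times_X\cdots\times_XB^\circ$. It parametrizes chains of free lines joining successive points $x_0,\dots,x_m$. For a suitable $m$, some fibre of $x_0$ has a component $W'$ on which $x_m$ is dominant. Let $\Sigma_k$ and $\Gamma_k$ be the closures of the images of $W'$ under $x_k$ and $(x_k,x_{k+1})$. Then (i) holds because $B$ is proper.

Truncating a chain is a smooth, hence open, morphism. So when the first $k$ links are fixed, the next one moves in a nonempty open subset of a fibre of $\ev_1|_{B^\circ}$. This gives (ii).
\end{proof}

\begin{proposition}\label{prop:barth}
Assume that $2r>n+2$. Then $\HH^*(X)$ is spanned by powers of $h$ in degrees less than $2r-n$.
\end{proposition}
\begin{proof}
Let $\widehat X=\Spec\bigoplus_{k\geq0}\HH^0(X,H^{k})$, with vertex $0$. Then $X^\times=\widehat X-\{0\}$ is the complement of the zero section in $H^{-1}$. We write $\Sigma_k^\times\subset X^\times$ and $\Gamma_k^\times\subset X^\times\times X^\times$ for the inverse images of the varieties in Lemma~\ref{lem:chain}.

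Let $\alpha\in\HH^j(X)$, with $1\leq j\leq2r-n-1$. We prove by induction on $k\geq1$ that $\alpha$ is negligible on $\Sigma_k^\times$. For $k=m$, this says that $\alpha$ vanishes on $X^\times$. By the Gysin sequence $\alpha$ is then divisible by $h$, and the proposition follows by induction on $j$.

The class $h$ has degree one on the fibres of $\M_1(1)\to\M_0(1)$. By the Leray--Hirsch theorem, $\ev_1^*\alpha=\alpha'+h\alpha''$ with $\alpha',\alpha''$ pulled back from $\M_0(1)$. So on $B$ we have
\begin{equation}\label{eq:diff}
\ev_2^*\alpha-\ev_1^*\alpha=(\ev_2^*h-\ev_1^*h)\,\alpha''.
\end{equation}
On the fibre of $\ev_1$ over the point $\Sigma_0$, this shows that $\ev_2^*\alpha$ is a multiple of $\ev_2^*h$. Since $h$ vanishes on $X^\times$, Lemma~\ref{lem:negl}(i) gives the case $k=1$.

Assume the claim for some $k\geq1$, and denote by $\alpha_1,\alpha_2$ the two pull-backs of $\alpha$ to $\Gamma_k^\times$. The class $\alpha_1$ is negligible by induction. The class $\alpha_2-\alpha_1$ is negligible by \eqref{eq:diff} and Lemma~\ref{lem:negl}(i). Hence $\alpha_2$ is negligible on $\Gamma_k^\times$.

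Now $\alpha_2$ is defined on the closure $Y$ of $\Gamma_k^\times$ in $\widehat X\times X^\times$. The boundary $Y-\Gamma_k^\times$ is $\{0\}\times\Sigma_{k+1}^\times$, and its codimension is
\[
\dim\Gamma_k+1-\dim\Sigma_{k+1}\geq2(r-1)+1-n\geq j.
\]
By Lemma~\ref{lem:negl}(ii), the class $\alpha_2$ is negligible on $Y$. Restricting to the boundary gives the claim for $k+1$.
\end{proof}

\section{The quantum differential equation}
When $4r>3n+2$ and $c\geq1$, we have
\begin{equation}\label{eq:range}
n\geq3,\qquad r\geq3,\qquad 2r>n+2,\qquad c<r,\qquad 2c<2r-n.
\end{equation}

\begin{proposition}\label{prop:qde}
Assume that $4r>3n+2$ and $c\geq1$. There is a polynomial $P\in\Q[x]$ of degree at most $c$, with $P(0)>0$ and $P(-1)\neq0$, such that
\begin{equation}\label{eq:J}
J_d=\frac{P(h)P(h+1)\cdots P(h+d-1)}{(h+1)_d^{\,n+1}}\qquad\text{for all }d\geq0.
\end{equation}
\end{proposition}
\begin{proof}
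For $0\leq j\leq n$, the coefficient of $q^d$ in $h*h^j$ lies in $\HH^{2(j+1-rd)}(X)$. It vanishes for $d\geq2$. For $d=1$ it has degree at most $2c$, so it is a multiple of a power of $h$ by Proposition~\ref{prop:barth}. Thus $h*h^j=h^{j+1}$ for $j<r-1$, and
\begin{equation}\label{eq:prod}
h*h^{r-1+k}=h^{r+k}+qg_kh^k\quad(0\leq k\leq c),\qquad
g_k=\frac{\langle h^{r-1+k},h^{n-k}\rangle_1}{\int_Xh^n}.
\end{equation}
We have $g_0=g_c>0$ by Lemma~\ref{lem:chain}.

By \eqref{eq:S}, we have $S(h^j)=D^jJ$ for $j<r$. As $c<r$, we also have
\[
S(h^{r+k})=DS(h^{r-1+k})-qg_kD^kJ\qquad(0\leq k\leq c).
\]
Since $h^{r+c}=0$ and $Dq=q(D+1)$, it follows that $D^{n+1}J=qP(D)J$, where
\begin{equation}\label{eq:P}
P(x)=\sum_{k=0}^cg_kx^k(x+1)^{c-k}.
\end{equation}
Comparing coefficients gives $(h+d)^{n+1}J_d=P(h+d-1)J_{d-1}$, which proves \eqref{eq:J}. Finally $P(0)=g_0$ and $P(-1)=(-1)^cg_c$.
\end{proof}

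\section{Automorphisms of stable maps}
In this section and the next one, we only assume that $r\geq3$.

Let $(C,x,f)$ be a point of $\M_1(d)$. Its virtual tangent space, as a virtual representation of its automorphism group, is
\begin{equation}\label{eq:T}
R\Gamma(C,f^*T_X)+\operatorname{def}(C,x)-\operatorname{aut}(C,x).
\end{equation}
The last two terms are the spaces of infinitesimal deformations and automorphisms of the pointed curve. Stable pointed curves of genus zero have no nontrivial automorphisms. Consequently a nontrivial automorphism of $(C,x,f)$ acts nontrivially on the union of the non-contracted components.

\begin{lemma}\label{lem:rank}
For a nontrivial automorphism $g$ of $(C,x,f)$, the moving part of \eqref{eq:T} has positive rank.
\end{lemma}
\begin{proof}
Let $f'\colon C'=C/\langle g\rangle\to X$ be the induced map, and $d'$ its degree. Then $d'<d$. The fixed part of $R\Gamma(C,f^*T_X)$ is $R\Gamma(C',f'^*T_X)$, which has rank $n+rd'$. So its moving part has rank $r(d-d')$.

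The space $\operatorname{aut}(C,x)$ is a direct sum over the non-contracted components, and each summand has dimension at most two. Consider an orbit of $k$ such components, each mapping with degree $e$ to its image in $C'$. It contributes at least $ke-1$ to $d-d'$. Its contribution to the moving part of $\operatorname{aut}(C,x)$ is at most $2(k-1)$ if $e=1$, and at most $2k$ if $e\geq2$. In both cases this is at most $2(ke-1)$.

The moving part of \eqref{eq:T} therefore has rank at least $(r-2)(d-d')>0$.
\end{proof}

The next lemma is the simplest case of the description in \cite{GT}.

\begin{lemma}\label{lem:sector}
The part of the inertia stack of $\M_1(p)$ where the automorphism has order divisible by $p$ is a disjoint union of stacks $I_\zeta$, indexed by the eigenvalue $\zeta\in\mu_p-\{1\}$ of the automorphism on $L^{-1}$. For each $\zeta$ there is a $\mu_p$-gerbe $\rho\colon I_\zeta\to B$, with the following properties.
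\begin{enumerate}[(i)]
\item The morphism $\rho$ commutes with $\ev_1$, and $L^p=\rho^*L$.
\item The fixed part of the obstruction theory is pulled back from $B$. In particular $\rho_*[I_\zeta]^{\vir}=p^{-1}[B]^{\vir}$.
\item We have $N_{I_\zeta}^\vee=\sum_{a=1}^{p-1}L^{-a}\otimes\rho^*E_a$, with classes $E_a\in K^0(B)$ independent of $\zeta$. The rank of $E_1$ is $r-1$, and the rank of $E_a$ is $r$ for $a\geq2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be an automorphism of order $p$ of a point $(C,x,f)$ of $\M_1(p)$. An orbit of non-contracted components on which $g$ acts nontrivially has total degree at least $p$. So the non-contracted components form a single orbit, and there are two cases.

If there is only one non-contracted component, then it is all of $C$, by stability. The map $f$ is a cyclic cover of degree $p$ of a line, ramified at $x$ and at one other point.

Otherwise there are $p$ non-contracted components, each of degree one, and they are permuted transitively. The component $C_0$ containing $x$ is then contracted. By stability at least two branches of $C$ are attached to $C_0$, and each contains a non-contracted component. Hence there are exactly $p$ branches, permuted transitively, and each consists of a single line.

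In both cases, the automorphism group acts faithfully on the component containing $x$. It is thus a group of rotations containing $g$, and its order divides $p$. So it is generated by $g$, and it acts faithfully on $L$. This gives the decomposition into the stacks $I_\zeta$, which are identified with each other by changing the generator.

The quotient $C/\langle g\rangle$, marked by the images of the two fixed points, is a point of $B$. Conversely, a two-pointed curve of the type parametrized by $B$ has a unique cyclic cover of degree $p$ branched exactly at the marked points, with prescribed monodromy at the first. In families this cover exists and is unique \'etale locally, and its automorphism group is $\mu_p$. It is unramified at the nodes. So passing to the quotient is a $\mu_p$-gerbe, both for curves and for stable maps, and (i) is clear. Assertion (ii) follows because the invariant part of $R\Gamma(C,f^*T_X)$ is the corresponding complex for the quotient map.

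The decomposition in (iii) is the decomposition by characters of $\mu_p$. Every connected component of $B$ contains a point at which the two markings are distinct points of a line, so the ranks can be computed for the cover $\pi\colon t\mapsto t^p$ of $\PP^1$, with $x=0$. As $\pi_*\Oc=\Oc\oplus\Oc(-1)^{p-1}$, each nontrivial character occurs $r$ times in $R\Gamma(C,f^*T_X)$. The space $\operatorname{def}(C,x)$ is zero. The space $\operatorname{aut}(C,x)$ is spanned by $t\partial_t$, which is invariant, and $t^2\partial_t$, which has the character of $L$.
\end{proof}

\section{A congruence for descendant invariants}
\begin{theorem}\label{th:cong}
Assume that $r\geq3$, and let $p$ be any prime. For $0\leq i\leq n$, the number $p^{r+i}\int_XJ_p\,h^{n-i}$ belongs to $\Zp$, and
\[
p^{r+i}\int_XJ_p\,h^{n-i}\equiv(-1)^r\int_XJ_1\,h^{n-i}\pmod{p\Zp}.
\]
\end{theorem}
\begin{proof}
Set $N=pr-2+i$ and $m=r-1+i$. The virtual dimensions of $\M_1(p)$ and $B$ are $N+n-i$ and $m+n-i$. Choose a positive integer $\nu$ prime to $p$, divisible by the orders of all automorphisms in $\M_1(p)$ whose order is prime to $p$. We apply \eqref{eq:KRR} to
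\[
E=(1-L^{-\nu})^N(1-H^{-1})^{n-i}\in K^0(\M_1(p)).
\]

An automorphism of order prime to $p$ acts trivially on $L^\nu$ and on $H$. On the corresponding component of the inertia stack, $\ch\Tr E$ is therefore $\nu^N\psi^Nh^{n-i}$ plus terms of higher codimension. The identity contributes $\nu^N\int_XJ_p\,h^{n-i}$. By Lemma~\ref{lem:rank}, the other such components have smaller virtual dimension, so they contribute zero.\\

We now compute the contribution of $I_\zeta$. Let $\Lambda$ be the localization of $\Z[y]$ at the maximal ideal $(p,y-1)$. When $a$ is prime to $p$, the element $(1-y^a)/(1-y)$ is a unit of $\Lambda$, with value $a$ at $y=1$. The ranks of the classes $E_a$ of Lemma~\ref{lem:sector} add up to $(p-1)r-1=N-m$. By \eqref{eq:gamma} we can thus write a finite sum
\begin{equation}\label{eq:kappa}
\frac{(1-y^\nu)^N}{\prod_{a=1}^{p-1}\lambda_{-y^a}(E_a)}=\sum_{k\geq0}(1-y)^{m-k}\kappa_k(y),\qquad\kappa_k\in F^k\otimes\Lambda,
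\end{equation}
where $\kappa_0\in\Lambda$ and $\kappa_0(1)=\nu^N/(p-1)!^{\,r}$. Let $R(y)\in K^0(B)\otimes\Lambda$ be the sum of the terms with $k\leq m$. For every $\zeta\in\mu_p$, including $\zeta=1$, set
\[
A_\zeta=\frac1p\int_{[B]^{\vir}}(\ch R)(\zeta e^{-\psi/p})\,(1-e^{-h})^{n-i}\td(T_B).
\]
When $\zeta\neq1$, this is the contribution of $I_\zeta$, by Lemma~\ref{lem:sector}. Indeed the terms of \eqref{eq:kappa} with $k>m$ integrate to zero for dimension reasons. Formula \eqref{eq:KRR} now gives
\begin{equation}\label{eq:int1}
\nu^N\int_XJ_p\,h^{n-i}+\sum_{\zeta\neq1}A_\zeta\in\Z.
\end{equation}

We claim that
\begin{equation}\label{eq:int2}
\sum_{\zeta\in\mu_p}A_\zeta\in\Zp.
\end{equation}
Put $K=K^0(B)\otimes\Zp$. The element $L^{-1}-1\in K$ is nilpotent, and the ring $\Zp[y]/(y^p-1)$ is local. Hence every polynomial in $\Z[y]$ outside $(p,y-1)$ is invertible in $K[y]/(y^p-L^{-1})$. So $R$ has an image $\sum_{a=0}^{p-1}R_ay^a$ in this ring, with $R_a\in K$. The substitutions $y=\zeta e^{-\psi/p}$ factor through this ring, and averaging over $\zeta$ leaves $\ch R_0$. By \eqref{eq:KRR} for the scheme $B$, the sum in \eqref{eq:int2} equals
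\[
\chi\big(B,R_0\,(1-H^{-1})^{n-i}\otimes\Oc^{\vir}\big)\in\Zp,
\]
as claimed.\\

Subtracting \eqref{eq:int2} from \eqref{eq:int1}, we obtain
\[
\nu^N\int_XJ_p\,h^{n-i}\equiv A_1\pmod{\Zp}.
\]
The integrand of $A_1$ starts in codimension $m+n-i$. Only its leading term contributes, so
\[
p^{m+1}A_1=\sum_{k=0}^mp^k\int_{[B]^{\vir}}\psi^{m-k}h^{n-i}\ch_k\big(\kappa_k(1)\big).
\]
Each integral belongs to $\Zp$, because $[B]^{\vir}$ is an integral cycle on a projective scheme and $\kappa_k(1)\in F^k\otimes\Zp$. By the string equation, the term with $k=0$ is
\[
\frac{\nu^N}{(p-1)!^{\,r}}\int_{[\M_1(1)]^{\vir}}\psi^{m-1}h^{n-i}=\frac{\nu^N}{(p-1)!^{\,r}}\int_XJ_1\,h^{n-i}.
\]
The theorem follows, since $m+1=r+i$ and $(p-1)!\equiv-1\pmod p$.
\end{proof}

\section{Cyclotomic exponents}
\begin{proposition}\label{prop:cyc}
Let $1\leq c\leq n$, and let $P\in\Q[x]$ have degree at most $c$, with $P(0)P(-1)\neq0$. Assume that for all large primes $p$, the polynomial
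\[
P_p(x)=p^{-c}\prod_{k=0}^{p-1}P(px+k)
\]
is $p$-integral modulo $x^{n+1}$, and is congruent to $(-1)^cP(x)$ modulo $(p,x^{n+1})$. Then $P=a\prod_{i=1}^c(x+b_i)$ with $a\neq0$, where the $b_i$ are rational numbers in $(0,1)$ and
\[
\prod_{i=1}^c\big(t-e^{2\pi\sqrt{-1}\,b_i}\big)\in\Z[t].
\]
\end{proposition}
\begin{proof}
Write $P=a\prod_i(x+b_i)$ with $b_i\in\overline\Q$. Let $p$ be large, and embed $\overline\Q$ in $\overline\Q_p$. Then $a$ and the $b_i$ are units, and distinct $b_i$ have distinct residues. By Hensel's lemma, a number $b_i$ whose residue lies in $\mathbb F_p$ belongs to $\Z_p$.

If $b_i\notin\Z_p$, then $\prod_{k=0}^{p-1}(px+k+b_i)$ reduces to a nonzero constant. If $b_i\in\Z_p$, there is a unique $k_i\in\{0,\dots,p-1\}$ such that $b_i'=(b_i+k_i)/p\in\Z_p$. This is Dwork's operation \cite{Dwo}. The product then equals $p(x+b_i')$ times a polynomial reducing to $-1$.

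Let $u$ be the number of indices $i$ such that $b_i\in\Z_p$. We have shown that $p^{c-u}P_p$ is $p$-integral, and reduces to a nonzero multiple of $\prod_{b_i\in\Z_p}(x+b_i')$. This reduction has degree $u\leq\deg P\leq c\leq n$. The integrality assumption therefore forces $u=c$. So $P$ has degree $c$, and splits over $\Q_p$ for all large $p$. By Chebotarev's theorem, all the $b_i$ are rational. The assumed congruence now gives
\begin{equation}\label{eq:dwork}
\prod_{i=1}^c(x+b_i')\equiv\prod_{i=1}^c(x+b_i)\pmod p.
\end{equation}

Let $Q$ be a common denominator of the $b_i$. For large $p$, the numbers $b_i'$ lie in $Q^{-1}\Z$ and in the interval $(-1/Q,1+1/Q)$, hence in $[0,1]$. The $b_i$ and $b_i'$ thus belong to a finite set of rational numbers independent of $p$. For large $p$ this set injects into $\mathbb F_p$, so \eqref{eq:dwork} is an equality of multisets $\{b_i'\}=\{b_i\}$.

It follows that $b_i\in[0,1]$, and the endpoints are excluded because $P(0)P(-1)\neq0$. Since $pb_i'\equiv b_i\pmod\Z$, the multiset of the roots of unity $e^{2\pi\sqrt{-1}\,b_i}$ is invariant under the $p$-th power map for all large $p$. By Dirichlet's theorem, it is invariant under the Galois group of $\Q(\mu_Q)$.
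\end{proof}

\begin{theorem}\label{th:main}
Let $X$ be a Fano manifold of dimension $n$, with $-K_X=rH$ and $4r>3n+2$. Then there are positive integers $w_0,\dots,w_{n+s}$ and $e_1,\dots,e_s$, satisfying $\sum w_i-\sum e_j=r$, and a positive rational number $\lambda$, such that for all $d\geq0$
\[
J_d=\lambda^d\,\frac{\prod_{j=1}^{s}\prod_{k=1}^{e_jd}(e_jh+k)}{\prod_{i=0}^{n+s}\prod_{k=1}^{w_id}(w_ih+k)}\in\HH^*(X).
\]
In particular, the quantum period of $X$ is
\[
\sum_{d\geq0}\frac{(e_1d)!\cdots(e_sd)!}{(w_0d)!\cdots(w_{n+s}d)!}\,(\lambda t^r)^d.
\]
\end{theorem}
\begin{proof}
If $c\leq0$, then $(X,H)=(\PP^n,\Oc(1))$ by \cite{KO}, and $J_d=(h+1)_d^{-n-1}$ by \cite{Giv}. We may therefore assume that $c\geq1$, so that \eqref{eq:range} holds.

Let $P$ be given by Proposition~\ref{prop:qde}. By \eqref{eq:J} we can write $J_d=j_d(h)$, with $j_d\in\Q[x]/(x^{n+1})$. When $p$ does not divide $\int_Xh^n$, Theorem~\ref{th:cong} says that $p^rj_p(px)$ is $p$-integral and congruent to $(-1)^rj_1(x)$ modulo $p$. On the other hand, \eqref{eq:J} gives
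\[
p^rj_p(px)=\frac{P_p(x)}{(x+1)^{n+1}\prod_{k=1}^{p-1}(px+k)^{n+1}},\qquad j_1(x)=\frac{P(x)}{(x+1)^{n+1}}.
\]
The denominators are units in $\Zp[x]/(x^{n+1})$, and $\prod_{k=1}^{p-1}(px+k)\equiv-1\pmod p$. Hence $P$ satisfies the hypotheses of Proposition~\ref{prop:cyc}. With the notation of that proposition, we have $a=P(0)/\prod b_i>0$ and
\begin{equation}\label{eq:hyp}
J_d=a^d\,\frac{(h+b_1)_d\cdots(h+b_c)_d}{(h+1)_d^{\,n+1}}.
\end{equation}

The polynomial $\prod(t-e^{2\pi\sqrt{-1}\,b_i})$ is a product of cyclotomic polynomials. By M\"obius inversion, there are positive integers $e_j,w_i$ such that
\[
\frac{\prod_{i=1}^c(t-e^{2\pi\sqrt{-1}\,b_i})}{(t-1)^{n+1}}=\frac{\prod_j(t^{e_j}-1)}{\prod_i(t^{w_i}-1)}.
\]
Comparing the orders at $t=1$, we see that there are $n+1$ more weights $w_i$ than degrees $e_j$. Comparing the degrees gives $\sum w_i-\sum e_j=r$. Now identify the roots of unity with the rational numbers in $(0,1]$, and use the identity
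\[
\prod_{k=1}^{ed}(eh+k)=e^{ed}\prod_{l=1}^{e}(h+l/e)_d,
\]
valid for every positive integer $e$. Then \eqref{eq:hyp} becomes the required formula, with $\lambda=a\prod w_i^{w_i}/\prod e_j^{e_j}$.
\end{proof}

\begin{example}
There are fourteen products of cyclotomic polynomials of degree four which do not vanish at $1$. So a Fano manifold of coindex four and dimension at least $15$ has one of fourteen explicit $J$-functions, up to rescaling. The parameters $b_i$ are those of the fourteen hypergeometric operators of Calabi--Yau type \cite{DM}.
\end{example}

\begin{remark}
The inequality $4r>3n+2$ cannot be replaced by $4r\geq3n+2$. For the Grassmannian $G(2,5)$ we have $n=6$ and $r=5$. By \cite{BCKS}, the coefficient of $t^{5d}$ in its quantum period is $u_d/d!^{\,5}$, where $u_d=\sum_k\binom dk^2\binom{d+k}{k}$ is Ap\'ery's sequence. The ratio $u_{d+1}/u_d$ tends to $(11+5\sqrt5)/2$, whereas the formula of Theorem~\ref{th:main} would give a rational limit.
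\end{remark}

\section{The spectrum of quantum multiplication}
Let $T$ be the spectral radius of the operator $c_1(X)*$ at $q=1$. The manifold $X$ is said to satisfy \emph{Conjecture $\Oc$} of \cite{GGI} if $T$ is a simple eigenvalue, and every eigenvalue of modulus $T$ is the product of $T$ and an $r$-th root of unity, where $r$ is the index.

\begin{proposition}
Assume that $4r>3n+2$, and let $b=\dim\HH^*(X)$. Then the characteristic polynomial of $h*$ at $q=1$ is $x^{b-r}(x^r-a)$, for some rational number $a>0$. In particular $X$ satisfies Conjecture $\Oc$.
\end{proposition}
\begin{proof}
This is clear for projective space, so we assume that $c\geq1$. Since $X$ contains a line, $r$ is its index. By \eqref{eq:prod}, the subspace $V=\Q[h]$ is stable under $h*$, and $1$ is a cyclic vector. The same equations give
\[
h^{*(n+1)}=(g_0+\dots+g_c)\,h^{*c}.
\]
By \eqref{eq:P}, the sum $g_0+\dots+g_c$ is the coefficient of $x^c$ in $P$, which is the positive number $a$ of \eqref{eq:hyp}. So the characteristic polynomial on $V$ is $x^c(x^r-a)$.

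The operator $h*$ is self-adjoint for the Poincar\'e pairing, so it preserves the orthogonal complement $V^\perp$. By Proposition~\ref{prop:barth} and Poincar\'e duality, $V^\perp$ is concentrated in degrees between $2r-n$ and $3n-2r$. Quantum corrections lower the degree by at least $2r-2$, and $2r-2>4n-4r$. Hence $h*$ acts on $V^\perp$ by the cup product with $h$, which is nilpotent.
\end{proof}

\begin{thebibliography}{BBFGK95}
\bibitem[Bar70]{Bar} W.~Barth, \emph{Transplanting cohomology classes in complex-projective space}, Amer. J. Math. 92 (1970).
\bibitem[BBD82]{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BBFGK95]{BBFGK} G.~Barthel, J.-P.~Brasselet, K.-H.~Fieseler, O.~Gabber and L.~Kaup, \emph{Rel\`evement de cycles alg\'ebriques et homomorphismes associ\'es en homologie d'intersection}, Ann. of Math. 141 (1995).
\bibitem[BCKS98]{BCKS} V.~Batyrev, I.~Ciocan-Fontanine, B.~Kim and D.~van Straten, \emph{Conifold transitions and mirror symmetry for Calabi--Yau complete intersections in Grassmannians}, Nuclear Phys. B 514 (1998).
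\bibitem[BPS25]{BPS} S.~Bai, D.~Pomerleano and P.~Seidel, \emph{$p$-adic Gamma classes and overconvergent Frobenius structures for quantum connections}, preprint, 2025.
\bibitem[Che24]{Che} Z.~Chen, \emph{On the exponential type conjecture}, preprint, 2024.
\bibitem[CK99]{CK} D.~Cox and S.~Katz, \emph{Mirror symmetry and algebraic geometry}, Amer. Math. Soc., 1999.
\bibitem[DM06]{DM} C.~Doran and J.~Morgan, \emph{Mirror symmetry and integral variations of Hodge structure underlying one-parameter families of Calabi--Yau threefolds}, in Mirror symmetry V, Amer. Math. Soc., 2006.
\bibitem[Dwo69]{Dwo} B.~Dwork, \emph{$p$-adic cycles}, Publ. Math. IH\'ES 37 (1969).
\bibitem[FL85]{FL} W.~Fulton and S.~Lang, \emph{Riemann--Roch algebra}, Springer, 1985.
\bibitem[Fuj90]{Fuj} T.~Fujita, \emph{Classification theories of polarized varieties}, Cambridge Univ. Press, 1990.
\bibitem[GGI16]{GGI} S.~Galkin, V.~Golyshev and H.~Iritani, \emph{Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures}, Duke Math. J. 165 (2016).
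\bibitem[Giv96]{Giv} A.~Givental, \emph{Equivariant Gromov--Witten invariants}, Internat. Math. Res. Notices (1996), no.~13.
\bibitem[Gol07]{Gol} V.~Golyshev, \emph{Classification problems and mirror duality}, London Math. Soc. Lecture Note Ser. 338, 2007.
\bibitem[GT14]{GT} A.~Givental and V.~Tonita, \emph{The Hirzebruch--Riemann--Roch theorem in true genus-$0$ quantum $K$-theory}, Math. Sci. Res. Inst. Publ. 62, 2014.
\bibitem[IR09]{IR} P.~Ionescu and F.~Russo, \emph{Manifolds covered by lines, defective manifolds and a restricted Hartshorne conjecture}, preprint, 2009.
\bibitem[KO73]{KO} S.~Kobayashi and T.~Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. 13 (1973).
\bibitem[Kol96]{Kol} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.
\bibitem[Muk89]{Muk} S.~Mukai, \emph{Biregular classification of Fano $3$-folds and Fano manifolds of coindex $3$}, Proc. Nat. Acad. Sci. U.S.A. 86 (1989).
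\bibitem[Prz07]{Prz} V.~Przyjalkowski, \emph{Quantum cohomology of smooth complete intersections in weighted projective spaces and in singular toric varieties}, Sb. Math. 198 (2007).
\bibitem[PS23]{PS} D.~Pomerleano and P.~Seidel, \emph{The quantum connection, Fourier--Laplace transform, and families of $A_\infty$-categories}, preprint, 2023.
\bibitem[Ton14]{Ton} V.~Tonita, \emph{A virtual Kawasaki--Riemann--Roch formula}, Pacific J. Math. 268 (2014).
\bibitem[Wi\'s90]{Wis} J.~Wi\'sniewski, \emph{On a conjecture of Mukai}, Manuscripta Math. 68 (1990).
\end{thebibliography}
\end{document}
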